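\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{KMS states of quantum spin chains with inverse-square interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\A}{\mathcal A}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\maketitle

\begin{abstract}
We study the KMS states of quantum spin chains with few-body interactions decaying like $r^{-2}$, for which the surface energy diverges logarithmically. We prove that the $\beta$-KMS state is unique whenever $\beta$ times the surface energy at scale $L$ is at most $(\frac12+o(1))\log L$. The constant $\frac12$ is optimal, and neither translation invariance nor any sign condition is required. The proof rests on a contraction estimate for a noncommutative variation. The method also gives the Thouless effect, with its sharp constant, for all translation invariant chains with an inverse-square tail, and the uniqueness of the KMS state of the Haldane--Shastry chain at every temperature.
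\end{abstract}

\section{Introduction}

This paper starts from an old question of quantum statistical mechanics: how slowly can the interaction of a spin chain decay before a phase transition becomes possible? H.~Araki \cite{ara} and A.~Kishimoto \cite{kis} proved that the KMS state is unique at every temperature when the interaction energy across a cut, called the surface energy, is bounded. For pair interactions of order $r^{-\alpha}$ this means $\alpha>2$, and F.~Dyson \cite{dys} showed that uniqueness can fail for $1<\alpha<2$. At $\alpha=2$, the energy and the entropy of a domain wall at scale $L$ are both of order $\log L$. Comparing them, D.~Thouless \cite{tho} predicted in 1969 that the spontaneous magnetization $m$ of a chain with couplings $J/r^2$ either vanishes or satisfies $2\beta Jm^2\ge1$. It can therefore only appear through a jump.

Much is known about this borderline for classical spins. The inverse-square Ising chain has a phase transition \cite{fs}, and uniqueness theorems with unbounded surface energy are given in \cite{rt,ss,ber}. B.~Simon and A.~Sokal \cite{ss} obtained the conclusion of Thouless for the Ising model under a hypothesis on the decay of correlations. M.~Aizenman, J.~Chayes, L.~Chayes and C.~Newman \cite{accn}, building on \cite{an}, proved it for ferromagnetic Ising and Potts chains. The sharp results depend on couplings or on the random-cluster representation, which general quantum chains do not possess. Long-range quantum chains have recently been studied through clustering estimates for $\alpha>2$ \cite{kk} and through transfer operators \cite{lr}. The jump is predicted for the quantum Ising chain \cite{db} and has been studied numerically \cite{hum}. To our knowledge, two problems have remained open. The first is to find how far the theorem of Araki and Kishimoto extends beyond bounded surface energy. The second is to prove the Thouless effect for general chains, which may be quantum or frustrated.

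We solve both problems for few-body interactions with inverse-square decay. Let $w(L)$ be the largest total norm of the interaction terms of diameter at most $L$ which cross a given bond. Theorem~\ref{unique} says that the $\beta$-KMS state is unique if
$$\beta\,\limsup_{L\to\infty}\frac{w(L)}{\log L}\le\frac12 .$$
The short-range part of the interaction may be arbitrarily strong, the chain need not be translation invariant, and the statement is false for every constant larger than $\frac12$. Next, consider a translation invariant chain whose interaction at a large distance $r$ is asymptotically $-T/r^2$, where $T$ is a two-site operator. Theorem~\ref{thouless} says that the difference $\Delta$ between the one-site marginals of two distinct pure phases satisfies
$$\beta\,(\Delta\otimes\Delta)(T)\ge2 .$$
For an Ising tail, this is the inequality $2\beta Jm^2\ge1$.

One step of our approach, the contraction of a variation, is in the spirit of J.~Renault's treatment \cite{ren} of the Radon--Nikodym problem. There, Gibbs states are the measures which factor through a sequence of conditional expectations $E_n$. Uniqueness is proved by showing that the variation of $E_n(f)$ contracts by factors $1-\epsilon_n$ with $\sum\epsilon_n=\infty$. A quantum chain has no such expectations. One of their properties survives: conditioning on a measurement made outside an interval leaves a state of small free energy inside. We then define the variation as the spread of an extensive observable over the states of small free energy, and we prove that it contracts from one scale to a larger one. If it did not, two such states could be told apart locally, and walls between them would have more entropy than energy. Conversely, a small variation makes walls cheap, and this accelerates the contraction.

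Several other ingredients are borrowed. Mixing trial states over the positions of the walls is the idea of \cite{tho,ss}. Here the walls are located by a maximal inequality, so that no decay of correlations is needed. Informationally complete measurements are used to compare a state with a product state as in \cite{bh}. The final passage from a bounded relative entropy to uniqueness is that of \cite{ara}.

Here is the plan of the paper. Section~2 defines the chains and their conditional states. Section~3 compares the energy and the entropy of domain walls. Section~4 introduces the variation and proves the contraction estimate, and Section~5 deduces the uniqueness theorem. Section~6, which does not use the variation, deals with the Thouless effect. The standard facts that we need on entropy and KMS states are stated in an appendix, as (A1)--(A7).

\section{Inverse-square chains}

We fix an integer $d\ge2$. For $X\subset\Z$ we put $\A_X=\bigotimes_{x\in X}M_d(\mathbf C)$, and we denote by $\nu_X$ the restriction of a state $\nu$ to $\A_X$. When $X$ is finite, states are identified with density matrices, and their norm distance is the trace distance. A finite set $X$ \emph{straddles} $b\in\Z$ if $\min X\le b<\max X$. It is \emph{cut} by a set $U$ if it meets both $U$ and its complement.

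\subsection{Interactions}

\begin{defn}
A \emph{chain} is an interval $\Lambda$, finite or equal to $\Z$, together with self-adjoint elements $\Phi(X)\in\A_X$ indexed by the non-empty finite sets $X\subset\Lambda$. It is an \emph{inverse-square chain} with constants $(q,v)$ if $\Phi(X)=0$ for $|X|>q$ and
\begin{equation}\label{decay}
\sum_{X\ni x,\ \diam X\ge r}\|\Phi(X)\|\le\frac v{r+1}\qquad(x\in\Lambda,\ r=0,1,2,\ldots).
\end{equation}
Its \emph{surface energy} at scale $L$ is
$$w_\Phi(L)=\sup_b\ \sum\{\|\Phi(X)\|:\ X\text{ straddles }b,\ \diam X\le L\}.$$
\end{defn}

\begin{ex}\label{power}
Suppose that $\Phi(X)=0$ for $|X|>q$, that $\sum_{X\ni x}\|\Phi(X)\|$ is bounded, and that
\begin{equation}\label{powerlaw}
\sum_{X\ni x,y}\|\Phi(X)\|\le\frac{J+o(1)}{|x-y|^2}\qquad\text{uniformly as }|x-y|\to\infty .
\end{equation}
A set of diameter at least $r$ which contains $x$ also contains a point at distance at least $r/2$ from $x$. Hence \eqref{decay} holds for some $v$. Grouping the sets by their end points gives $w_\Phi(L)\le(J+o(1))\log L$.
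\end{ex}

All chains below are inverse-square chains. For a finite interval $I\subset\Lambda$ we define
$$H_I=\sum_{X\subset I}\Phi(X),\qquad W_I=\sum_{X\text{ cut by }I}\Phi(X).$$
A set which is cut by $I$ and contains $x\in I$ has diameter at least $\operatorname{dist}(x,\Z\setminus I)$. Therefore
\begin{equation}\label{surface}
\|W_I\|\le2v\log(|I|+1).
\end{equation}

When $\Lambda=\Z$, the limits $\lim_{I\uparrow\Z}e^{itH_I}ae^{-itH_I}$ define a one-parameter automorphism group of $\A_\Z$ (\cite{br}, Theorem 6.2.4). We study its $\beta$-KMS states for $0<\beta<\infty$. Since these are the $1$-KMS states of $\beta\Phi$, we take $\beta=1$ whenever $\beta$ is not displayed. If all the $\Phi(X)$ are diagonal, the KMS states correspond to the classical Gibbs measures (\cite{ren0}, Section II.5). Thus classical chains are included.

We put $\rho_I=e^{-H_I}/\Tr e^{-H_I}$. The \emph{free energy} of a state $\nu$ of $\A_I$ is the relative entropy
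$$F_I(\nu)=S(\nu\|\rho_I)=\nu(H_I)-S(\nu)+\log\Tr e^{-H_I}\ \ge0,$$
where $S(\nu)$ is the von Neumann entropy.

\subsection{Conditional states}

A \emph{measurement} in a unital C$^*$-algebra is a finite family $(P_\xi)$ of positive elements with sum $1$. Let $\nu$ be a state of $\A_\Lambda$ and let $(P_\xi)$ be a measurement in $\A_{\Lambda\setminus I}$. The outcome $\xi$ has probability $p_\xi=\nu(P_\xi)$. When $p_\xi>0$, it defines the \emph{conditional state} $\nu^\xi(a)=\nu(aP_\xi)/p_\xi$ of $\A_I$.

\begin{defn}
Let $h\ge0$. A state $\nu$ of $\A_\Lambda$ is \emph{$h$-stable} if, for every finite interval $I\subset\Lambda$ and every measurement in $\A_{\Lambda\setminus I}$,
$$\sum_\xi p_\xi F_I(\nu^\xi)\le4v\log(|I|+1)+2h|I| .$$
\end{defn}

\begin{defn}
A \emph{field of range $R$} on a finite chain $\Lambda$ is a family of self-adjoint elements $A(Y)\in\A_Y$, indexed by the non-empty sets $Y\subset\Lambda$ with $\diam Y<R$, such that $\sum_{Y\ni x}\|A(Y)\|\le1$ for all $x$. For an interval $I\subset\Lambda$ and $t\in\mathbf R$, we put
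$$A_I=\sum_{Y\subset I}A(Y),\qquad \rho_I^t=\frac{e^{-H_I+tA_I}}{\Tr e^{-H_I+tA_I}} .$$
\end{defn}

Note that $\|A_I\|\le|I|$. The state $\rho_I^t$ minimizes $F_I(\nu)-t\nu(A_I)$. Comparing it with $\rho_I$ gives $F_I(\rho_I^t)\le2|t||I|$. Comparing $\rho_I^{\pm h}$ with an arbitrary state $\nu$, and using $F_I(\rho_I^{\pm h})\ge0$, gives
\begin{equation}\label{range}
\rho_I^{-h}(A_I)-\frac{F_I(\nu)}h\ \le\ \nu(A_I)\ \le\ \rho_I^{h}(A_I)+\frac{F_I(\nu)}h\qquad(h>0).
\end{equation}

\begin{prop}\label{stable}
\begin{enumerate}
\item Every KMS state of a chain on $\Z$ is $0$-stable.
\item On a finite chain with a field, $\rho_\Lambda^t$ is $|t|$-stable.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\nu$ be the state in question and fix $I$. Put $B=W_I$ in the first case and $B=W_I-t\sum_{Y\cap I\ne\emptyset}A(Y)$ in the second. Removing $B$ from the Hamiltonian gives a product state $\rho_I\otimes\chi$ with $S(\nu\|\rho_I\otimes\chi)\le2\|B\|$, by (A4). Apply the measurement to both states. The monotonicity (A1) gives
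$$\sum_\xi p_\xi F_I(\nu^\xi)+\sum_\xi p_\xi\log\frac{p_\xi}{\chi(P_\xi)}\le2\|B\| .$$
The second sum is non-negative, and we conclude by \eqref{surface}.
\end{proof}

\section{Domain walls}

Let $\nu,\nu'$ be states of $\A_\Lambda$. For $U\subset\Lambda$, with $U^c=\Lambda\setminus U$, we define
$$\psi_U=\nu_U\otimes\nu'_{U^c},\qquad c_U(X)=(\psi_U+\psi_{U^c}-\nu-\nu')(\Phi(X)).$$
The number $c_U(X)$ vanishes unless $X$ is cut by $U$. It depends only on the unordered partition of $X$ induced by $U$, and $|c_U(X)|\le4\|\Phi(X)\|$. We write $c_b(X)$ when $U=\Lambda\cap(-\infty,b]$.

There is another description of $c_U(X)$. On two copies of the chain, consider the state $\Omega=\nu\otimes\nu'$ and the interaction $\Phi^{(2)}=\Phi\otimes1+1\otimes\Phi$. If $U$ is finite and $u$ is the self-adjoint unitary which exchanges the two copies over $U$, then
\begin{equation}\label{replica}
c_U(X)=\Omega\big(u\,\Phi^{(2)}(X)\,u-\Phi^{(2)}(X)\big).
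\end{equation}

\begin{defn}
The \emph{energy at scale $L$ of a wall} between $\nu$ and $\nu'$ placed at $b$ is
$$e_{b,L}(\nu,\nu')=\frac12\sum_{\diam X\le L}c_b(X).$$
\end{defn}

The next proposition says that, if two states of small free energy can be told apart on short blocks, then a wall between them has at least as much energy as entropy.

\begin{prop}\label{wall}
Let $\Lambda$ be a chain of length $3MK\ell$, divided into $3MK$ consecutive blocks $G$ of length $\ell$, and put $L=K\ell$. Let $\nu,\nu'$ be states of $\A_\Lambda$. Suppose that there are projections $P_G\in\A_G$ such that
$$\frac1{3MK}\sum_G\big(\nu(1-P_G)+\nu'(P_G)\big)\le\epsilon .$$
Then there is $b$ with $(b-L,b+L]\subset\Lambda$ and
$$(1-12\epsilon)\log K\le e_{b,L}(\nu,\nu')+\frac{F_\Lambda(\nu)+F_\Lambda(\nu')}{2M}+6v+\log2 .$$
\end{prop}

\begin{proof}
Group the blocks into $M$ cells of $3K$ blocks, and let $G_{j,1},\ldots,G_{j,K}$ be the middle $K$ blocks of the cell $j$. Choose $\mathbf k=(k_1,\ldots,k_M)$ uniformly in $\{1,\ldots,K\}^M$, and let $b_j$ be the right end point of $G_{j,k_j}$. Let $U$ be the set of $x\in\Lambda$ for which the number of $j$ with $b_j<x$ is even.

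We first bound the free energy of the trial states from above. The interval $(b_j-L,b_j+L]$ lies in the cell $j$. Hence a set of diameter at most $L$ straddles at most one $b_j$, and it is cut by $U$ exactly when it straddles one. By \eqref{decay}, the terms of diameter greater than $L$ have total norm at most $|\Lambda|v/L=3Mv$. Subadditivity of the entropy gives $S(\psi_U)+S(\psi_{U^c})\ge S(\nu)+S(\nu')$. Thus
\begin{equation}\label{upper}
F_\Lambda(\psi_U)+F_\Lambda(\psi_{U^c})\le F_\Lambda(\nu)+F_\Lambda(\nu')+2\sum_{j=1}^Me_{b_j,L}(\nu,\nu')+12Mv .
\end{equation}

We now bound it from below. Let $(Z_G)$ and $(Z'_G)$ be the outcomes of the commuting observables $2P_G-1$ in the states $\nu$ and $\nu'$. We take these two families independent of each other and of $\mathbf k$. The outcomes in the state $\psi_U$ are then realized by $Y_G=Z_G$ for $G\subset U$ and $Y_G=Z'_G$ for $G\subset U^c$. Call $G$ \emph{bad} if $Z_G=-1$ or $Z'_G=1$, and let $n_j$ be the number of bad blocks in the cell $j$. By hypothesis, $\sum_j\E n_j\le3MK\epsilon$.

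Let $\hat k_j$ be the smallest $t\in\{1,\ldots,K\}$ which maximizes $(-1)^{j-1}\sum_{i\le t}Y_{G_{j,i}}$. If $\hat k_j=t>k_j$, then at least half of the blocks $G_{j,i}$ with $k_j<i\le t$ are bad. If $\hat k_j=t<k_j$, the same is true of the blocks with $t<i\le k_j$.

For a given set of bad blocks, at most $2n_j$ values of $k$ admit a $t>k$ such that at least half of the indices in $(k,t]$ are bad. To see this, take the smallest such $k$ and a corresponding $t$, discard the values in $[k,t)$, and repeat. The intervals $(k,t]$ so obtained are disjoint, and each step discards at most twice as many values as its interval contains bad indices. The same count holds for $t<k$. Since $k_j$ is independent of the bad blocks, the probability that $\hat k_j\ne k_j$ is at most $4\E n_j/K$.

By (A2) and (A3),
$$\E F_\Lambda(\psi_U)\ge I(\mathbf k;Y)\ge M\log K-\sum_jH(k_j\,|\,Y)\ge M\big((1-12\epsilon)\log K-\log2\big).$$
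The same bound holds for $\psi_{U^c}$, with the opposite sign in the definition of $\hat k_j$. It remains to take the expectation of \eqref{upper} and to divide by $2M$.
\end{proof}

We always have $|e_{b,L}|\le2w_\Phi(L)$. The following small improvement will allow us to include the critical constant in the uniqueness theorem.

\begin{lem}\label{theta}
There is $\theta<1$, depending only on $d,q,v$, such that for every finite chain, every field and every $h\in[0,1]$,
$$|e_{b,L}(\rho_\Lambda^h,\rho_\Lambda^{-h})|\le2\theta\,w_\Phi(L).$$
\end{lem}

\begin{proof}
Put $\nu=\rho^h_\Lambda$ and $\nu'=\rho_\Lambda^{-h}$. Let $|Y|\le q$ and let $Q\in\A_Y$ be a minimal projection. Choose a unitary $g\in\A_Y$ with $\nu(g^*Qg)\ge d^{-q}$. The terms of $H_\Lambda-hA_\Lambda$ which meet $Y$ have total norm at most $q(v+1)$, so that $S(g\nu g^*\|\nu)\le2q(v+1)$ by (A5). Measuring $Q$ and using (A1), we get
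$$d^{-q}\log\frac1{\nu(Q)}-\log2\le2q(v+1).$$
Hence the density matrix $\nu_Y$ is at least $\epsilon_0 1$, where $\epsilon_0\in(0,1)$ depends only on $d,q,v$.

Let $X$ straddle $b$, with $|X|\le q$, and let $u$ exchange the two copies over $Y=X\cap(-\infty,b]$. By \eqref{replica}, $c_b(X)=4\|\Phi(X)\|\,\Omega(D)$, where $D$ is a self-adjoint contraction which anticommutes with $u$. For real $s,t$ we have $(sD+tu)^2\le s^2+t^2$, and therefore $\Omega(D)^2+\Omega(u)^2\le1$. Since $\Omega(u)=\Tr(\nu_Y\nu'_Y)\ge\epsilon_0$, we can take $\theta=(1-\epsilon_0^2)^{1/2}$.
\end{proof}

The energy of walls also controls the relative entropy of two KMS states.

\begin{lem}\label{swap}
Let $\omega,\omega'$ be KMS states of a chain on $\Z$, with $\omega$ extremal. If the numbers $c_b(X)$ attached to this pair satisfy $\sup_b\sum_X|c_b(X)|<\infty$, then $\omega=\omega'$.
\end{lem}

\begin{proof}
The state $\Omega=\omega\otimes\omega'$ is a KMS state for $\Phi^{(2)}$. Let $I=(a,b]$ and let $u$ exchange the two copies over $I$. On the first copy of $\A_I$, the states $\Omega(u\cdot u)$ and $\Omega$ restrict to $\omega'_I$ and $\omega_I$. By (A1), (A5) and \eqref{replica},
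$$S(\omega'_I\|\omega_I)\le\sum_Xc_I(X)\le\sum_X|c_a(X)|+\sum_X|c_b(X)|+4v .$$
Indeed, a set of diameter at most $|I|$ straddles at most one of $a$ and $b$, and the other terms which meet $I$ have total norm at most $v$. The bound is uniform in $I$, and (A6) applies.
\end{proof}

\section{Contraction of the variation}

In this section we fix the constants $(q,v)$ and a function $w$. We denote by $\mathcal C$ the class of all finite chains with constants $(q,v)$ and $w_\Phi\le w$. This class is stable under restriction to a subinterval. It is also stable under \emph{juxtaposition}, which means placing chains side by side with no interaction between them. The letter $C$ denotes constants which depend only on $d,q,v$.

\begin{defn}
For an integer $R\ge2$ and $h>0$, the \emph{variation} of the class $\mathcal C$ is
$$\var_R(h)=\sup\frac{\rho_\Lambda^h(A_\Lambda)-\rho_\Lambda^{-h}(A_\Lambda)}{|\Lambda|},$$
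where the supremum is taken over the chains of $\mathcal C$ and their fields of range $R$. For $s>0$ we put $V(s)=\sup_{R\ge2}\var_R(R^{-s})$.
\end{defn}

The function $t\mapsto\rho^t_\Lambda(A_\Lambda)$ is the derivative of the convex function $\log\Tr e^{-H_\Lambda+tA_\Lambda}$. Hence $\var_R$ is non-decreasing, $V$ is non-increasing, and both take their values in $[0,2]$.

By \eqref{range}, the variation bounds the spread of $\nu(A_I)/|I|$ over the states whose free energy is small compared with $h|I|$. It takes the place of the variation of $E_n(f)$ in \cite{ren}. We shall also use it in the following dual form.

\begin{lem}\label{dual}
Let $I$ be a chain of $\mathcal C$. Let $\alpha(Y)\ge0$ be weights, indexed by the non-empty sets $Y\subset I$ with $\diam Y<R$, such that $\sum_{Y\ni x}\alpha(Y)\le1$ for all $x$. Then, for every state $\nu$ of $\A_I$ and every $h>0$,
$$\sum_Y\alpha(Y)\,\|\nu_Y-(\rho_I)_Y\|\le|I|\var_R(h)+\frac{F_I(\nu)}h .$$
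\end{lem}

\begin{proof}
Take the field $A(Y)=\alpha(Y)\operatorname{sign}(\nu_Y-(\rho_I)_Y)$. The left side equals $\nu(A_I)-\rho_I(A_I)$. Apply \eqref{range} to $\nu$ and to $\rho_I$.
\end{proof}

We first show that a small variation makes walls cheap. Put $N=q^2$ and $s_k=\frac14k^{1/N}$.

\begin{lem}\label{cheap}
Let $\Lambda$ be a chain whose finite subintervals belong to $\mathcal C$. Let $k\ge1$ and let $\nu,\nu'$ be $2^{1-k}$-stable states of $\A_\Lambda$. Then, for every $b$,
$$\sum_{2^{k-1}\le\diam X<2^k}|c_b(X)|\le C\big(V(s_k)+2^{-s_k}\big).$$
\end{lem}

\begin{proof}
Only the sets $X$ which straddle $b$ and have at most $q$ points contribute. They lie in $\Gamma=\Lambda\cap(b-2^k,b+2^k]$. Put $R_i=2^{\lceil k^{i/N}\rceil}$ for $0\le i\le N$. There are fewer than $N$ distances between distinct points of $X$, so one of the intervals $[R_i,R_{i+1})$, $0\le i<N$, contains none of them. It is thus enough to fix $i$ and to bound the sum over the family $\mathcal X$ of the contributing sets with no distance in $[R_i,R_{i+1})$. Write $R=R_i$ and $\ell=R_{i+1}$. Since $\log_2R\le2k^{i/N}$ and $\log_2\ell\ge k^{(i+1)/N}$, we have
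\begin{equation}\label{scales}
\ell^{-1/2}\le R^{-s_k},\qquad\ell^{-1/4}\le2^{-s_k}.
\end{equation}

The integer $\ell$ divides $2^k$. Divide $(b-2^k,b+2^k]$ into $2^{k+1}/\ell$ intervals of length $\ell$, and let $I$ range over their non-empty intersections with $\Lambda$. No such $I$ straddles $b$. For $X\in\mathcal X$, we call the non-empty sets $X\cap I$ the \emph{pieces} of $X$. They have diameter less than $\ell$, hence less than $R$.

Fix a measurement in $M_d(\mathbf C)$ whose elements span $M_d(\mathbf C)$, and perform it at every site of $\Gamma$. For $Y\subset I$, put
$$D_\nu(Y)=\sum_\xi p_\xi\,\|\nu^\xi_Y-(\rho_I)_Y\|,$$
where $\xi$ ranges over the outcomes on $\Gamma\setminus I$. In the state $\nu$, the conditional law of the outcomes on $Y$ given $\xi$ differs from their law in the state $\rho_I$ by at most $D_\nu(Y)$ on average, in $\ell^1$ norm.

Let $Y_1,\ldots,Y_p$ be subsets of distinct intervals $I_1,\ldots,I_p$. Replace the outcomes on these sets, one set at a time, by independent outcomes drawn from $\rho_{I_j}$. This shows that their joint law in the state $\nu$ is within $\sum_jD_\nu(Y_j)$ of their joint law in the state $\bigotimes_j\rho_{I_j}$. On at most $q$ sites, the norm distance between two states is at most $C$ times the $\ell^1$ distance between their laws of outcomes, because the measurement spans the algebra.

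We apply this to the pieces of $X$, to the pieces on the left of $b$, and to the pieces on the right of $b$, both for $\nu$ and for $\nu'$. The four states which define $c_b(X)$ are then close, on $\A_X$, to the same product state. We obtain
$$|c_b(X)|\le C\|\Phi(X)\|\sum_{Y\text{ piece of }X}\big(D_\nu(Y)+D_{\nu'}(Y)\big).$$

Let $\alpha(Y)$ be the sum of $\|\Phi(X)\|$ over the sets $X\in\mathcal X$ which have $Y$ as a piece. By \eqref{decay}, $\sum_{Y\ni x}\alpha(Y)\le v2^{1-k}$. We apply Lemma~\ref{dual}, with $h=\ell^{-1/2}$, to each conditional state $\nu^\xi$ on each $I$. Since $\nu$ is $2^{1-k}$-stable and $|I|\le\ell\le2^k$, this gives
$$\sum_I\sum_{Y\subset I}\alpha(Y)D_\nu(Y)\le\frac{2^{k+1}}\ell\,v2^{1-k}\Big(\ell\var_R(\ell^{-1/2})+\ell^{1/2}\big(4v\log(\ell+1)+4\big)\Big).$$
The right side is at most $C(\var_R(\ell^{-1/2})+\ell^{-1/4})$. The same bound holds for $\nu'$, and \eqref{scales} completes the proof.
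\end{proof}

We now show that cheap walls force the variation to contract. Let $e(L)$ be the supremum of $|e_{b,L}(\rho_\Lambda^h,\rho_\Lambda^{-h})|$ over the chains of $\mathcal C$, their fields of any range, all $b$ and all $h\in[0,1/L]$. We put
$$\kappa=\limsup_{L\to\infty}\frac{e(L)}{\log L}.$$

\begin{prop}\label{contraction}
Let $0<\epsilon<\frac1{100}$ and $\lambda>1$ satisfy $(1-100\epsilon)(1-\lambda^{-1})>\kappa$. Then there is $\eta>0$ such that, for all sufficiently large $s$,
$$V(\lambda s)\le\max\{(1-\epsilon)V(s),\,2^{-\eta s}\}.$$
\end{prop}

\begin{proof}
Choose $\eta>0$ such that
\begin{equation}\label{eta}
(1-100\epsilon)\Big(1-\frac{1+5\eta}\lambda\Big)>\kappa .
\end{equation}
In particular $1+5\eta<\lambda$. We shall find $h_0>0$, independent of $R$, such that
\begin{equation}\label{step}
\var_R(h^\lambda)\le\max\{(1-\epsilon)\var_R(h),\,h^\eta\}\qquad\text{for }h\le\min\{h_0,1/R\}.
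\end{equation}
The proposition follows by taking $h=R^{-s}$. Below, ``$h$ small'' always refers to a threshold which does not depend on $R$.

Suppose that the inequality in \eqref{step} fails for some small $h\le1/R$. Put $\delta=\var_R(h)$, so that $\delta\ge\var_R(h^\lambda)>h^\eta$. Define
$$\ell_0=\lceil h^{-1-2\eta}\rceil,\quad m=\lceil h^{-3\eta}\rceil,\quad\ell=m\ell_0,\quad K=\lfloor h^{-\lambda}/\ell\rfloor,\quad L=K\ell\le h^{-\lambda}.$$
There are a chain $\Lambda$ of $\mathcal C$ and a field of range $R$ such that the states $\nu=\rho_\Lambda^{h^\lambda}$ and $\nu'=\rho_\Lambda^{-h^\lambda}$ satisfy
$$\nu(A_\Lambda)-\nu'(A_\Lambda)>(1-\epsilon)\delta|\Lambda| .$$
Juxtaposing $3L$ copies of the chain and of the field, we may assume that $|\Lambda|=3ML$ for an integer $M$.

Divide $\Lambda$ into blocks $G$ of length $\ell$, and each block into $m$ intervals $I$ of length $\ell_0$. Put
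$$B_G=\sum_{I\subset G}A_I,\qquad t_G^\pm=\sum_{I\subset G}\rho_I^{\pm h}(A_I),\qquad g_G=t_G^+-t_G^-\in[0,\delta\ell].$$
The terms of the field which straddle a given point have total norm at most $R$. Hence $\|A_\Lambda-\sum_GB_G\|\le R|\Lambda|/\ell_0\le h^{2\eta}|\Lambda|$. For $h$ small, it follows that
\begin{equation}\label{gap}
\sum_G\big(\nu(B_G)-\nu'(B_G)\big)\ge(1-2\epsilon)\delta|\Lambda| .
\end{equation}

Let $Z_G$ and $Z'_G$ be independent random variables with the laws of $B_G$ in the states $\nu$ and $\nu'$. We claim that, for $h$ small,
\begin{equation}\label{tails}
\E(Z_G-t_G^+)_+\le\epsilon\delta\ell,\qquad\E(t_G^--Z'_G)_+\le\epsilon\delta\ell .
\end{equation}
Let $I_1,\ldots,I_m$ be the intervals of $G$. We can write $Z_G=\xi_1+\cdots+\xi_m$, where the $\xi_i$ are the outcomes of the commuting observables $A_{I_i}$ in the state $\nu$. Let $f_i$ be the free energy of the conditional state on $I_i$ given $\xi_1,\ldots,\xi_{i-1}$. By \eqref{range} and Proposition~\ref{stable},
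$$\E(\xi_i\,|\,\xi_1,\ldots,\xi_{i-1})\le\rho_{I_i}^h(A_{I_i})+\frac{f_i}h,\qquad\E f_i\le4v\log(\ell_0+1)+2 .$$
The martingale differences $\xi_i-\E(\xi_i\,|\,\xi_1,\ldots,\xi_{i-1})$ have variance at most $\ell_0^2$. Therefore
$$\frac1\ell\,\E(Z_G-t_G^+)_+\le\frac1{\sqrt m}+\frac{4v\log(\ell_0+1)+2}{h\ell_0}=O(h^{3\eta/2}).$$
Since $\delta>h^\eta$, this proves the first inequality in \eqref{tails}. The second is proved in the same way from the lower bound in \eqref{range}.

Consider the non-negative random variable
$$D_G=(t_G^+-Z_G)_++(Z'_G-t_G^-)_++(\delta\ell-g_G).$$
By \eqref{tails}, $\E D_G\le(1+2\epsilon)\delta\ell-\nu(B_G)+\nu'(B_G)$. By \eqref{gap}, the average of $\E D_G$ over the blocks is at most $4\epsilon\delta\ell$.

Let $t_G=\frac12(t_G^++t_G^-)$ and let $P_G$ be the spectral projection of $B_G$ for $[t_G,\infty)$. If one of the events $\{Z_G<t_G\}$ and $\{Z'_G\ge t_G\}$ occurs, then $D_G\ge\delta\ell-g_G/2\ge\delta\ell/2$. If both occur, then $D_G\ge\delta\ell$. Hence
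$$\nu(1-P_G)+\nu'(P_G)\le\frac{2\,\E D_G}{\delta\ell},$$
and the average of the left side over the blocks is at most $8\epsilon$.

We can now apply Proposition~\ref{wall}. We have $h^\lambda\le1/L$, and $F_\Lambda(\nu)$ and $F_\Lambda(\nu')$ are at most $2h^\lambda|\Lambda|\le6M$. Thus
$$(1-96\epsilon)\log K\le e(L)+6+6v+\log2 .$$
The integers $K$ and $L$ do not depend on $R$. As $h\to0$, we have $L\to\infty$ and $\log K/\log L\to1-(1+5\eta)/\lambda$. For $h$ small, this contradicts \eqref{eta}.
\end{proof}

\section{Beyond bounded surface energy}

\begin{thm}\label{unique}
Let $\Phi$ be an inverse-square chain on $\Z$ and let $\beta>0$. Assume that
$$\beta\,\limsup_{L\to\infty}\frac{w_\Phi(L)}{\log L}\le\frac12 .$$
Then $\Phi$ has exactly one $\beta$-KMS state.
\end{thm}

\begin{proof}
We take $\beta=1$. We use the class $\mathcal C$ defined by the constants of $\Phi$ and by $w=w_\Phi$. It contains the restrictions of $\Phi$ to all finite intervals. Proposition~\ref{contraction} will be applied twice.

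By Lemma~\ref{theta}, $\kappa\le\theta<1$. The proposition therefore applies with $\epsilon$ small enough and $\lambda$ large enough. The limit $V(\infty)$ of the non-increasing function $V$ then satisfies $V(\infty)\le(1-\epsilon)V(\infty)$. Hence $V(s)\to0$ as $s\to\infty$.

The states in the definition of $e(L)$ are $2^{1-k}$-stable whenever $2^{k-1}\le L$. By Lemma~\ref{cheap},
$$e(L)\le C\sum_{1\le k\le1+\log_2L}\big(V(s_k)+2^{-s_k}\big)=o(\log L).$$
Thus $\kappa=0$, and the proposition now applies with $\epsilon=\frac1{200}$ and with every $\lambda>1$. Choose $\lambda>1$ such that $\lambda^{2N}(1-\epsilon)\le1$. For large $s$, the function $f(s)=s^{2N}V(s)$ satisfies
$$f(\lambda s)\le\max\{f(s),\,(\lambda s)^{2N}2^{-\eta s}\}.$$
Since $f$ is bounded on bounded intervals, it is bounded. Therefore $V(s_k)=O(k^{-2})$.

Let $\omega$ be an extremal KMS state, which exists by (A6), and let $\omega'$ be any KMS state. Both are $0$-stable by Proposition~\ref{stable}. Lemma~\ref{cheap} gives
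$$\sup_b\sum_X|c_b(X)|\le C\sum_{k\ge1}\big(V(s_k)+2^{-s_k}\big)<\infty .$$
By Lemma~\ref{swap}, $\omega'=\omega$.
\end{proof}

\begin{cor}
Under the assumptions of Example~\ref{power}, the $\beta$-KMS state is unique when $2\beta J\le1$. In particular, if \eqref{powerlaw} holds with $J=0$, it is unique at every temperature.
\end{cor}

For instance, the last assertion covers arbitrary pair interactions of order $1/(r^2\log r)$, whose surface energy can be unbounded.

\begin{ex}\label{ising}{\it The classical Ising chain.}
Consider the Hamiltonian $-\sum_{x<y}J_{y-x}\sigma_x\sigma_y$, where $\sigma_x=\pm1$ and $J_r=J/r^2$ for $r\ge2$. Then $w_\Phi(L)\sim J\log L$. J.~Imbrie and C.~Newman \cite{in} (see also \cite{dgt}) proved that, if $2\beta J>1$ and $J_1$ is large enough, the spontaneous magnetization is positive. Hence the constant $\frac12$ in Theorem~\ref{unique} cannot be increased.
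\end{ex}

\begin{rem}
The bound $|X|\le q$ is used in Lemmas~\ref{theta} and~\ref{cheap}. We do not know whether the theorem holds for interactions among arbitrarily many spins.
\end{rem}

\section{Application to the Thouless effect}

In this section $\Phi$ is a translation invariant inverse-square chain on $\Z$. A \emph{pure phase} at inverse temperature $\beta$ is an extreme point of the set of translation invariant $\beta$-KMS states.

Let $T$ be a self-adjoint element of $M_d(\mathbf C)\otimes M_d(\mathbf C)$. For $x<y$, let $T_{xy}$ be its copy in $\A_{\{x,y\}}$. We denote by $\Phi_T$ the pair interaction $\Phi_T(\{x,y\})=-T_{xy}/(y-x)^2$.

\begin{defn}
The chain $\Phi$ has \emph{tail} $T$ if $w_{\Phi-\Phi_T}(L)=o(\log L)$.
\end{defn}

\begin{thm}\label{thouless}
Suppose that $\Phi$ has tail $T$. Let $\omega$ and $\omega'$ be distinct pure phases at inverse temperature $\beta$, and let $\Delta=\omega_{\{0\}}-\omega'_{\{0\}}$. Then
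$$\beta\,(\Delta\otimes\Delta)(T)\ge2 .$$
\end{thm}

\begin{proof}
We take $\beta=1$ and fix $\epsilon>0$. There is a local self-adjoint element $a$ with $\omega(a)>\omega'(a)$. By (A7), the average of the translates of $a$ which belong to $\A_{[1,\ell]}$ has a variance tending to $0$ in both states as $\ell\to\infty$. By Chebyshev's inequality, there are an integer $\ell$ and a spectral projection $P\in\A_{[1,\ell]}$ of this average such that $\omega(1-P)+\omega'(P)\le\epsilon$.

Apply Proposition~\ref{wall} to the restrictions of $\omega$ and $\omega'$ to $\Lambda=[1,3MK\ell]$, with the translates of $P$. By translation invariance, the wall energy which occurs there equals $e_{0,K\ell}(\omega,\omega')$. By Proposition~\ref{stable}, the free energies are $O(\log M)$ for fixed $K$ and $\ell$. Letting $M\to\infty$, we obtain
\begin{equation}\label{balance}
(1-12\epsilon)\log K\le e_{0,K\ell}(\omega,\omega')+6v+\log2\qquad(K\ge1).
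\end{equation}

Exactly $r$ pairs of sites at distance $r$ straddle $0$. Hence
$$e_{0,L}(\omega,\omega')=\frac12\sum_{r\le L}\frac{a_r}r+o(\log L),$$
where
$$a_r=\big(\omega_{\{0,r\}}+\omega'_{\{0,r\}}-\omega_{\{0\}}\otimes\omega'_{\{0\}}-\omega'_{\{0\}}\otimes\omega_{\{0\}}\big)(T).$$
By (A7), the Ces\`aro means of $(a_r)$ converge to $(\Delta\otimes\Delta)(T)$. Summation by parts then gives $e_{0,L}(\omega,\omega')/\log L\to\frac12(\Delta\otimes\Delta)(T)$. We divide \eqref{balance} by $\log K$ and let first $K\to\infty$, then $\epsilon\to0$.
\end{proof}

In Example~\ref{ising}, we have $\beta(\Delta\otimes\Delta)(T)\le4\beta J$, and there can be two pure phases as soon as $4\beta J>2$. Thus the constant $2$ is optimal.

\begin{cor}\label{jump}
Suppose that $\Phi$ has tail $T$.
\begin{enumerate}
\item At each temperature, the number of pure phases is finite.
\item Let $T=J\,\sigma\otimes\sigma$, where $J>0$ and $\sigma\in M_d(\mathbf C)$ is self-adjoint. Let $2m(\beta)$ be the length of the interval of values of $\omega_{\{0\}}(\sigma)$, as $\omega$ ranges over the translation invariant $\beta$-KMS states. Then either there is only one such state, or
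$$2\beta J\,m(\beta)^2\ge1 .$$
The set $\{\beta:m(\beta)>0\}$ is closed in $(0,\infty)$, and $m$ is discontinuous at each of its boundary points.
\end{enumerate}
\end{cor}

\begin{proof}
The theorem gives $\beta\|T\|\,\|\Delta\|^2\ge2$. The one-site marginals of distinct pure phases are thus uniformly separated in a compact set, which proves the first assertion.

For the second, two distinct pure phases satisfy $\beta J\Delta(\sigma)^2\ge2$ and $|\Delta(\sigma)|\le2m(\beta)$. This gives the alternative. The function $m$ is upper semicontinuous by (A6), and the last sentence follows.
\end{proof}

\begin{ex}{\it The quantum Ising chain.}
Consider the Hamiltonian
$$-J\sum_{x<y}\frac{\sigma^3_x\sigma^3_y}{(y-x)^2}-\gamma\sum_x\sigma^1_x\qquad(J>0),$$
where the $\sigma^i$ are the Pauli matrices. Here $m(\beta)$ is the spontaneous magnetization. For every transverse field $\gamma$, it is either $0$ or at least $(2\beta J)^{-1/2}$. The alternative persists when any translation invariant finite-range interaction is added, frustrated or not. The corollary does not decide for which parameters the chain is ordered.
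\end{ex}

When the tail is more regular, there are no other KMS states than the mixtures of pure phases. The proof adapts a shift argument known for classical chains (see \cite{fvv}, and Chapter 9 of \cite{geo}).

\begin{prop}\label{shift}
If $w_{\Phi-\Phi_T}$ is bounded, then every KMS state of $\Phi$ is translation invariant.
\end{prop}

\begin{proof}
It suffices to consider an extremal KMS state $\omega$. Let $\tau$ be the translation by one site, and put $I=[-n,n]$, $I'=[-n,n-1]$ and $I''=[-n+1,n]$. Let $u\in\A_I$ be a unitary such that $\pi=u^*\cdot u$ permutes the sites of $I$ cyclically and agrees with $\tau$ on $\A_{I'}$. Write
$$H_I+W_I=H_{I'}+B'+C'=H_{I''}+B''+C'',$$
where $B'$ [resp.\ $B''$] is the sum of the $\Phi_T(\{x,y\})$ with $y\notin I$ and $x\in I'$ [resp.\ $x\in I''$]. The remainders $C'$ and $C''$ have norm at most $v+2\sup_Lw_{\Phi-\Phi_T}(L)$. Moreover $\pi(H_{I'})=H_{I''}$ and
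$$\|\pi(B')-B''\|\le2\|T\|\sum_{r\ge1}r\big(r^{-2}-(r+1)^{-2}\big)<\infty .$$
By (A5) and (A1), $S((\omega\circ\tau)_{I'}\|\omega_{I'})$ is bounded in $n$. Since $\omega\circ\tau$ is a KMS state, (A6) gives $\omega\circ\tau=\omega$.
\end{proof}

\begin{ex}{\it The Haldane--Shastry chain} \cite{hal,sha}.
Consider the Hamiltonian
$$J\sum_{x<y}\frac{\mathbf S_x\cdot\mathbf S_y}{(y-x)^2},$$
with any spin and with $J$ of either sign. The connected group $SU(2)$ acts continuously on the finite set of pure phases, so it fixes each of them. Thus $\mathbf S_0$ has expectation zero in every pure phase, and $(\Delta\otimes\Delta)(T)=0$ for any two of them. By Theorem~\ref{thouless}, there is only one pure phase. By Proposition~\ref{shift}, this chain has a unique KMS state at every temperature.
\end{ex}

\appendix

\section{Relative entropy and KMS states}

We state here the known results used above. For density matrices, $S(\nu\|\rho)=\Tr\nu(\log\nu-\log\rho)$. For states of $\A_\Z$, $S(\nu\|\rho)$ is Araki's relative entropy, which equals $\sup_IS(\nu_I\|\rho_I)$. The first three facts can be found in \cite{op} and \cite{ct}.

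\begin{itemize}
\item[(A1)] Relative entropy is non-negative. It does not increase when both states are composed with a unital completely positive map, such as a restriction or a measurement. The von Neumann entropy is subadditive.

\item[(A2)] (Holevo's bound.) Let $\mathbf k$ be a random variable with finitely many values, and let $Y$ be the outcome of a fixed measurement in a state $\psi_{\mathbf k}$. Put $\bar\psi=\E\psi_{\mathbf k}$. For every state $\rho$,
$$\E S(\psi_{\mathbf k}\|\rho)=S(\bar\psi\|\rho)+\E S(\psi_{\mathbf k}\|\bar\psi)\ge I(\mathbf k;Y),$$
where $I(\mathbf k;Y)$ is the mutual information.

\item[(A3)] (Fano's inequality.) If $k$ takes at most $K$ values and some function of $Y$ differs from $k$ with probability $p$, then $H(k\,|\,Y)\le\log2+p\log K$.
\end{itemize}

The remaining facts concern an inverse-square chain on $\Z$. We refer to Sections 4.3, 5.3, 5.4 and 6.2 of \cite{br}, and to \cite{jp} for (A5).

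\begin{itemize}
\item[(A4)] (The Gibbs condition.) Let $\omega$ be a KMS state and let $B\in\A_\Z$ be self-adjoint. The perturbed state $\tilde\omega$ obtained by removing $B$ from the Hamiltonian satisfies
$$S(\omega\|\tilde\omega)+S(\tilde\omega\|\omega)=\tilde\omega(B)-\omega(B)\le2\|B\| .$$
For $B=W_I$, it has the form $\rho_I\otimes\chi$, where $\chi$ is a state of $\A_{\Z\setminus I}$.

\item[(A5)] If $\omega$ is a KMS state and $u\in\A_I$ is unitary, then
$$S\big(\omega(u^*\cdot u)\,\|\,\omega\big)=\omega\big(u^*(H_I+W_I)u-(H_I+W_I)\big).$$

\item[(A6)] The $\beta$-KMS states form a non-empty weak$^*$ compact convex set. If $\beta_n\to\beta$, every limit point of a sequence of $\beta_n$-KMS states is a $\beta$-KMS state. If $\omega$ is an extremal KMS state and $\omega'$ is a KMS state with $S(\omega'\|\omega)<\infty$, then $\omega'=\omega$. Indeed, $\omega'$ is then normal with respect to $\omega$, and an extremal KMS state is the only normal KMS state in its representation.

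\item[(A7)] If the chain is translation invariant, then every pure phase $\omega$ is ergodic for the translation $\tau$. That is, for all $a,a'\in\A_\Z$,
$$\frac1n\sum_{r=1}^n\omega(a\,\tau^r(a'))\longrightarrow\omega(a)\,\omega(a').$$
\end{itemize}

The identities in (A4) and (A5) also hold for the Gibbs state of any Hamiltonian on a finite chain, by a direct computation with density matrices.

\end{document}
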